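# Unconditional well-posedness of the many-body Maxwell–Pauli equations in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Maxwell–Pauli equations describe $N$ electrons with spin interacting with static nuclei and with their own classical electromagnetic field. Local well-posedness has been open even for one electron and regular data. We prove that finite-energy weak solutions exist locally, are unique, conserve energy and depend continuously on the data. They are global in the regime of stability of matter, and $H^2$ regularity persists.

## 1. The problem and the result

Let $\psi(t)\in L^2(\mathbb R^{3N};(\mathbb C^2)^{\otimes N})$, and let $A(t)$ be a real divergence-free field on $\mathbb R^3$. Write $p_j=-i\nabla_j$, and let $\sigma_j$ be the Pauli matrices of particle $j$. Set
$$H(A)=\sum_{j=1}^N\big[(p_j+A(x_j))^2+g\,\sigma_j\cdot\operatorname{curl}A(x_j)\big]+V .$$
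Here $g\in\mathbb R$, and $V$ is a finite real linear combination of Coulomb potentials $|x_j-x_k|^{-1}$ and $|x_j-R_l|^{-1}$. The Pauli operator corresponds to $g=1$, and the spinless operator to $g=0$. Put
$$L_j(b)=b(x_j)\cdot p_j+p_j\cdot b(x_j)+g\,\sigma_j\cdot\operatorname{curl}b(x_j),$$
and define the current $J=J(\psi,A)$ by
$$\int J\cdot b=\sum_j\big\langle\psi,[L_j(b)+2(A\cdot b)(x_j)]\psi\big\rangle .$$
With $\Box=\partial_t^2-\Delta$, the Leray projection $\mathbb P$ and a constant $\kappa>0$, the system is
$$i\partial_t\psi=H(A)\psi,\qquad \Box A=-\kappa\,\mathbb PJ(\psi,A).\tag{MP}$$
The physical equations of [K1] take this form after a parabolic rescaling and removal of a time-dependent phase. The energy is
$$\mathcal E=\langle\psi,H(A)\psi\rangle+\mathcal F(A),\qquad \mathcal F(A)=\tfrac1{2\kappa}\big(\|\dot A\|_2^2+\|\nabla A\|_2^2\big).$$
For states $\mathbf u=(\psi,A,\dot A)$ with divergence-free fields, we use the spaces
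$$\mathcal X=H^1\times H^1\times L^2,\quad \mathcal X_-=L^2\times H^{1/2}\times H^{-1/2},\quad \mathcal X_+=H^2\times H^2\times H^1 .$$
A *finite-energy solution* is a distributional solution in $L^\infty_{\rm loc}\mathcal X$. It is automatically weakly continuous in $\mathcal X$. No energy inequality is assumed.

### Previous results

- **One spinless particle, with a Hartree term.** Guo, Nakamitsu and Strauss [GNS] constructed weak solutions. Nakamura and Wada [NW] proved global well-posedness above the energy space. Bejenaru and Tataru [BT] reached the energy space, with uniqueness among limits of regular solutions or in auxiliary spaces.
- **Many spinless particles.** Petersen [P] proved local existence and uniqueness in $H^2\times H^{3/2}\times H^{1/2}$. He stated the case with spin as an open problem.
- **With spin.** Kieffer [K1] constructed global finite-energy weak solutions for fermions when $\alpha\le0.06$ and $\alpha^2\max Z_l\le0.041$. Here $\alpha$ is the fine structure constant and $Z_l$ are the nuclear charges. Uniqueness was not obtained. In [K2, §6.1] he poses local well-posedness, for example in $\mathcal X_+$, and global continuation as open problems.
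- **Elliptic approximations.** Germain, Mauser and Möller [GMM] proved local well-posedness in $H^s$, $s>3/2$, for one-body Pauli models in which the wave equation is replaced by a Poisson equation.

I know of no earlier uniqueness theorem for (MP) with $g\neq0$, and no global well-posedness theorem for $N\ge2$, even with $g=0$.

### What is new

**Theorem.** Let $N$, $g$, $\kappa$ and $V$ be arbitrary as above.

**(a) Unconditional uniqueness.** If $\mathbf u,\mathbf u'$ are finite-energy solutions on a compact interval $I$, bounded by $R$ in $\mathcal X$, then
$$\|\mathbf u(t)-\mathbf u'(t)\|_{\mathcal X_-}\le C(R,|I|)\,\|\mathbf u(s)-\mathbf u'(s)\|_{\mathcal X_-}\qquad(s,t\in I).$$

**(b) Well-posedness.** Every datum in $\mathcal X$ has a unique maximal finite-energy solution. Its lifespan is bounded below in terms of the norm of the datum. It is continuous in $\mathcal X$ and conserves $\|\psi\|_2$ and $\mathcal E$. On compact subintervals of its lifespan, it depends continuously on the datum in $\mathcal X$.

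**(c) Continuation.** At a finite endpoint of the lifespan, $\limsup\|\nabla A(t)\|_2=\infty$.

**(d) Regularity.** For data in $\mathcal X_+$, the solution is continuous in $\mathcal X_+$ on its whole lifespan, and depends continuously on the datum in $\mathcal X_+$.

**Corollary.** For $\|\psi_0\|_2=1$, the system is globally well-posed in $\mathcal X$ and in $\mathcal X_+$ in each of these cases:

1. $g=1$, antisymmetric $\psi_0$, and the physical molecular potential with $\alpha<0.06$ and $\alpha^2\max Z_l<0.041$;
2. $g=1$, one electron, and one nucleus of charge below the critical charge $Z_c$ of [FLL];
3. $g=1$ and $V\ge0$;
4. $g=0$ and any $V$.

*Proof.* By (b) and (c), it suffices to have
$$\langle\psi,H(A)\psi\rangle+\tfrac{1-\eta}{2\kappa}\|\nabla A\|_2^2\ge-C$$
for some $\eta>0$ and all normalized $\psi$ in the relevant symmetry class. Antisymmetry is preserved by uniqueness.

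With $\eta=0$, this bound is proved in [LLS] for $\alpha\le0.06$ and $\alpha^2\max Z_l\le0.041$, and in [FLL] for $Z<Z_c=\mathrm{const}\cdot\alpha^{-2}$. In atomic units, $\alpha$ enters the static energy only through the factor $\alpha^{-2}$ in the field energy. Applying those theorems with a slightly larger $\alpha$ gives cases 1 and 2. In case 3, $H(A)\ge0$. Case 4 follows from the diamagnetic and Hardy inequalities. ∎

In particular, Kieffer's solutions are unique and conserve energy. Whether blow-up occurs for $Z>Z_c$ is not decided here.

### Method

Ma, Cao, Huang and Lin [MCHL] give an error analysis for a conservative Galerkin discretization of the spinless system. They measure the error by a covariant energy built with the *rough* potential. The dangerous term in its time derivative pairs a current with the time derivative of a potential, and it cancels against the field energy.

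Like them, we use a conservative Galerkin scheme to construct solutions (§7), and an analogue of their error functional appears when we compare solutions in the energy norm (§8).

Comparing two rough solutions also requires dispersion. From [BT] we take the topology $\mathcal X_-$, the use of unit cubes and square functions on time scale $\lambda^{-1}$, and the idea of bootstrapping local smoothing. Their dyadic estimates lose a factor $\lambda^\varepsilon$, which the spin term cannot afford. We replace their wave packet parametrix by a nonresonance estimate (Lemma 3) and a self-improving Morawetz inequality (Proposition 8). Short-time Strichartz estimates, due to Burq–Gérard–Tzvetkov and Koch–Tzvetkov, were used for the spinless system in [NW].

## 2. Conventions and standard facts

The parameters $\lambda,\mu,\nu,M$ range over $\{1,2,4,\dots\}$. The Littlewood–Paley piece $u_\lambda=P_\lambda u$ has Fourier support in $\lambda/2\le|\xi|\le2\lambda$, or in $|\xi|\le2$ if $\lambda=1$. We say that a function with this support *has frequency* $\lambda$. On such functions, a derivative is $\lambda$ times convolution with a kernel of bounded $L^1$ norm.

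The notation $X\lesssim\lambda^{s+}$ means $X\le C_\varepsilon\lambda^{s+\varepsilon}$ for every $\varepsilon>0$. We write $L^pL^q=L^p_tL^q_x$. In §§3–6, $I=[0,T]$ with $T\le1$, functions on $I$ are extended by zero, and constants do not depend on $T$.

When a particle $j$ is fixed, we regard wave functions as functions of $x=x_j$ with values in the Hilbert space $\mathcal K$ of all remaining variables and spins. Then $P_\lambda$ acts in $x_j$. We write $|\psi|_j$ for the pointwise $\mathcal K$-norm and $L^q_j=L^q(\mathbb R^3;\mathcal K)$, often omitting $j$. Sobolev, Bernstein and Strichartz inequalities hold for Hilbert-valued functions.

The Hölder, Sobolev and Hardy inequalities give
$$\langle\psi,H(A)\psi\rangle\ge\tfrac12\|\nabla\psi\|_2^2-C(1+\|\nabla A\|_2^4)\|\psi\|_2^2.\tag{2.1}$$
For $A,A'$ bounded in $H^1$, they also give
$$|\langle v,(H(A)-H(A'))u\rangle|\lesssim\|A-A'\|_3\|u\|_{H^1}\|v\|_{H^1}.\tag{2.2}$$
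In both estimates, integrate the curl by parts. Similarly,
$$|J|\lesssim\sum_j\big(|\psi|_j|\nabla_j\psi|_j+|A||\psi|_j^2\big).\tag{2.3}$$
Thus $J$ is bounded in $L^{3/2}\subset H^{-1/2}$ on bounded subsets of $\mathcal X$.

The operator $H(A)+\Delta$ is infinitesimally $\Delta$-bounded, uniformly for $A$ bounded in $H^1$. Hence $H(A)$ is self-adjoint on $H^2$, with equivalent graph norm. If $A\in C^1H^1$, then $t\mapsto H(A(t))$ is $C^1$ into $\mathcal L(H^2,L^2)$. Kato's theorem [Ka] then gives a unitary propagator, and $H^2$ data give solutions in $CH^2\cap C^1L^2$.

An *$H^1$ solution for $A$* is a function $\phi\in L^\infty H^1$ with $i\dot\phi=H(A)\phi$. Since $\dot\phi\in L^\infty H^{-1}$, it conserves its $L^2$ norm and is determined by its value at one time.

Put $\omega=(1-\Delta)^{1/2}$. We use three free estimates on $\mathbb R^3$:
$$\|e^{it\Delta}f\|_{L^pL^q}\lesssim\|f\|_2\qquad(2/p+3/q=3/2,\ p\ge2),\tag{2.4}$$
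$$\|e^{it\Delta}f\|_{L^4_xL^2_t}\lesssim\|f\|_{\dot H^{-1/4}},\tag{2.5}$$
$$\|e^{-it\omega}f_\mu\|_{L^p([0,1];L^s)}\lesssim\mu^{1-2/s}\|f\|_2\qquad(1/p+1/s=1/2,\ s<\infty).\tag{2.6}$$
For (2.4) and the version of (2.6) with $|D|$, see [KT]. The difference $\omega-|D|$ is bounded on $L^2$ and is handled by Duhamel's formula. Estimate (2.5) follows from polar coordinates, Plancherel in $t$, Minkowski's inequality and the Stein–Tomas estimate $\|\widehat{F\,dS}\|_4\lesssim\|F\|_{L^2(S^2)}$.

For a real field $A$, the function $z=A+i\omega^{-1}\dot A$ satisfies
$$\partial_t(e^{it\omega}z)=ie^{it\omega}\omega^{-1}(\Box A+A).\tag{2.7}$$

## 3. Trilinear estimates

In this section, $u,v$ are $\mathcal K$-valued and $n$ is scalar, all on $\mathbb R\times\mathbb R^3$. The letter $Q$ ranges over unit lattice cubes. Set
$$\delta_hu(t)=e^{-ih\Delta}u(t+h)-u(t),\qquad \|u\|_{\rm loc}=\sup_Q\|u\|_{L^2(\mathbb R\times Q)}.$$
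For $u$ of frequency $\lambda$ and $n$ of frequency $\mu$, define
$$\|u\|_Z=\|u\|_{L^\infty L^2}+\|u\|_{L^2L^2}+\sup_{h>0}\frac{\|\delta_hu\|_{L^2L^2}}{h^{1/2}+\lambda h},$$
$$\|n\|_W=\Big(\sum_Qn_Q^2\Big)^{1/2}+\mu^{-5/4}\|n\|_{L^2L^\infty}+\sup_{h>0}\frac{\|n(\cdot+h)-n\|_{L^2L^2}}{h^{1/2}+\mu h},$$
where $n_Q=\sup_{|I'|\le1/\mu}\|n\|_{L^2_x(Q)L^\infty_t(I')}$ and $I'$ ranges over intervals. Spatial translations, and hence convolutions with integrable kernels, are bounded in all these norms.

If $u=\sum_l1_{I_l}u^l$ with disjoint intervals $I_l$, then
$$\|\delta_hu\|_{L^2L^2}^2\le\sum_l\big(\|\delta_hu^l\|_{L^2L^2}^2+4h\|u^l\|_{L^\infty L^2}^2\big).\tag{3.1}$$
Indeed, if exactly one of $t,t+h$ lies in $I_l$, it lies within $h$ of an endpoint. The same inequality holds for ordinary time differences.

Let $E_M$ replace $e^{-it\Delta}u(t)$ by its mean on each interval $[k/M,(k+1)/M)$, and then apply $e^{it\Delta}$. This is the orthogonal projection in $L^2L^2$ onto piecewise free solutions. Put $r_M(u)=\|u-E_Mu\|_{L^2L^2}$. The variance identity gives
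$$r_M(u)^2\le M\int_0^{1/M}\|\delta_hu\|^2_{L^2L^2}\,dh.\tag{3.2}$$
Finally, put $\|u\|_Y^2=\sum_k\|u\|^2_{L^4_xL^2_t([k/\lambda,(k+1)/\lambda))}$. Comparable values of $\lambda$ give equivalent norms.

**Lemma 1.** Let $u$ have Fourier support in $\lambda/4\le|\xi|\le4\lambda$, or in $|\xi|\le4$ if $\lambda=1$. Then $\|E_Mu\|_Y\lesssim\lambda^{-1/4}M^{1/2}\|u\|_{L^2L^2}$ for $M\ge\lambda$, and
$$\|u\|_{L^2L^6}+\lambda^{1/4}\|u\|_Y\lesssim\lambda^{1/2}\|u\|_{L^2L^2}+\sum_{\lambda\le M\le\lambda^2}M^{1/2}r_M(u).$$

*Proof.* Both squared norms on the left are subadditive over time intervals. If $u=E_Mu$, then (2.4) and (2.5) bound the left side by $CM^{1/2}\|u\|_{L^2L^2}$. For $\lambda=1$, use Bernstein instead of (2.5). In general, write
$$u=E_\lambda u+\sum_{\lambda\le M<\lambda^2}(E_{2M}-E_M)u+(u-E_{\lambda^2}u).$$
The summands have $L^2L^2$ norm at most $r_M(u)$. For the last term, use Bernstein and $\|\cdot\|_Y\le\|\cdot\|_{L^2L^4}$. ∎

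Fix a Schwartz function $\chi$ with $\chi\ge1$ on the unit cube and Fourier support in $|\xi|\le1/4$. Let $\chi_Q$ be its lattice translates. Duhamel's formula gives
$$\sum_Q\|[e^{-ih\Delta},\chi_Q]f\|_2^2\lesssim h^2\|f\|_{H^1}^2.$$
So for $u$ of frequency $\lambda$ and $\lambda\le M\le\lambda^2$, (3.2) implies
$$r_M(u)+\|r_M(\chi_Qu)\|_{\ell^2_Q}\lesssim\frac\lambda M\|u\|_Z.\tag{3.3}$$
Lemma 1 then yields
$$\|u\|_{L^2L^6}\lesssim\lambda^{1/2}\|u\|_Z,\qquad \big\|\|\chi_Qu\|_Y\big\|_{\ell^2_Q}\lesssim\lambda^{1/4}\|u\|_Z.\tag{3.4}$$

**Lemma 2 (comparable frequencies).** Let $u,v$ have frequencies comparable to $\lambda$. Let $n$ have frequency $\mu\lesssim\lambda$, with $\|n\|_W\le1$. Then
$$\iint|n||u|^2\lesssim\lambda^{1/2+}\|u\|_{\rm loc}\|u\|_Z.\tag{3.5}$$
If $\|u\|_Z+\lambda^{1/2}\|u\|_{\rm loc}\le1$, then also
$$\iint|n||u||v|\lesssim\min\big(\mu^{5/12},\ \mu^{3/2}\lambda^{-1/2}\big)\|v\|_Z.\tag{3.6}$$

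*Proof.* Hölder's inequality gives $\iint_{\mathbb R\times Q}|n||f_1||f_2|\lesssim n_Q\|f_1\|_Y\|f_2\|_Y$. Since $r_M(\chi_Qu)\le\|\chi_Qu\|_{L^2L^2}\lesssim\|u\|_{\rm loc}$, Lemma 1 gives
$$\|\chi_Qu\|_Y^2\lesssim\lambda^{-1/2+}\|u\|_{\rm loc}\Big(\lambda\|\chi_Qu\|_{L^2L^2}+\sum_{\lambda\le M\le\lambda^2}M\,r_M(\chi_Qu)\Big).$$
By (3.3), the bracket has $\ell^2_Q$ norm $\lesssim\lambda^{1+}\|u\|_Z$. Multiplying by $n_Q$ and summing proves (3.5).

For (3.6), use $|u|\le|E_M(\chi_Qu)|+|(1-E_M)(\chi_Qu)|$ on $Q$. By Lemma 1 and (3.4), the first part contributes at most
$$C\sum_Qn_Q\,\lambda^{-3/4}M^{1/2}\|\chi_Qv\|_Y\lesssim(M/\lambda)^{1/2}\|v\|_Z.$$
For the second part, put $n$ in $L^2L^\infty$ and $v$ in $L^\infty L^2$. By (3.3), it contributes at most $C\mu^{5/4}(\lambda/M)\|v\|_Z$. Choosing $M\sim\lambda\mu^{5/6}$ gives the first bound.

Bernstein's inequality for $\chi_Qn$ gives $\sum_Q\|n\|^2_{L^\infty(\mathbb R\times Q)}\lesssim\mu^3$. Hence the integral is also $\lesssim\mu^{3/2}\|u\|_{\rm loc}\|v\|_{L^2L^2}$, which is the second bound. ∎

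**Lemma 3 (separated frequencies).** Let $u$ have frequency $\nu$, and let $v$ have frequency $\lambda\le2^{-10}\nu$. Let $n$ have frequency $\mu\lesssim\nu$, with $\|n\|_W\le1$. Then
$$\Big|\iint n\langle v,u\rangle_{\mathcal K}\Big|\lesssim\frac{\lambda^{1/2}}\nu\Big(\|u\|_Z\|v\|_{L^2L^6}+\|v\|_Z\min\{\|u\|_{L^2L^6},\lambda\|u\|_{\rm loc}\}\Big).\tag{3.7}$$
In particular,
$$\Big|\iint n\langle v,u\rangle_{\mathcal K}\Big|\lesssim\lambda\nu^{-3/4}\|u\|_Z\|v\|_Z.\tag{3.8}$$

*Proof.* Take $M=2^{-10}\nu^2$. Let $R_M$ be a smooth cutoff in the time frequency $\tau$, equal to $1$ for $|\tau|\le M$ and to $0$ for $|\tau|\ge2M$. Write $n^{\rm lo}=R_Mn$ and $n^{\rm hi}=n-n^{\rm lo}$, and likewise for $v$. The integral equals
$$\iint n^{\rm hi}\langle v,u\rangle+\iint n^{\rm lo}\langle v^{\rm lo},R_{4M}u\rangle+\iint n^{\rm lo}\langle v^{\rm hi},u\rangle.$$

The difference bound in $W$ gives $\|n^{\rm hi}\|_{L^2L^2}\lesssim\nu^{-1}$. On the Fourier supports of $R_{4M}u$ and $v^{\rm hi}$, we have $|\tau+|\xi|^2|\gtrsim\nu^2$. There the average of $|e^{ih(\tau+|\xi|^2)}-1|^2$ over $0<h<\nu^{-2}$ is bounded below. Plancherel therefore gives
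$$\|R_{4M}u\|_{L^2L^2}\lesssim\nu^{-1}\|u\|_Z,\qquad\|v^{\rm hi}\|_{L^2L^2}\lesssim\nu^{-1}\|v\|_Z.$$

The first two integrals are thus bounded by $C\nu^{-1}\|u\|_Z\|v\|_{L^2L^\infty}$, and $\|v\|_{L^2L^\infty}\lesssim\lambda^{1/2}\|v\|_{L^2L^6}$.

The third is bounded by $C\|u\|_{L^2L^6}\|v^{\rm hi}\|_{L^2L^3}\lesssim\lambda^{1/2}\|u\|_{L^2L^6}\|v^{\rm hi}\|_{L^2L^2}$. It is also bounded by
$$C\sum_Qn_Q\|u\|_{\rm loc}\|\chi_Qv^{\rm hi}\|_{L^2L^\infty}\lesssim\lambda^{3/2}\|u\|_{\rm loc}\|v^{\rm hi}\|_{L^2L^2}.$$
This proves (3.7). For (3.8), use (3.4) and $\min(\nu^{1/2},\lambda)\le\nu^{1/4}\lambda^{1/2}$. ∎

**Lemma 4 (waves).** If $n=\sum_l1_{I_l}e^{-it\omega}P_\mu f_l$, with disjoint intervals $I_l\subset[0,1]$, then $\|n\|_W^2\lesssim\sum_l\|f_l\|_2^2$.

*Proof.* By (3.1) and subadditivity of the other squared norms, it suffices to treat one wave on $[0,1]$. The $L^2L^\infty$ bound is (2.6) with $p=s=4$, followed by Bernstein. The difference bound follows from $\|\dot n\|_2\lesssim\mu\|f\|_2$.

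The fundamental theorem of calculus gives
$$n_Q\le\sup_{0<t<1}\|n(t)\|_{L^2(Q)}+\mu^{-1}\sup_{0<t<1}\|\dot n(t)\|_{L^2(Q)}.$$
The symbols of $e^{-it\omega}P_\mu$ and $\mu^{-1}\omega e^{-it\omega}P_\mu$ have uniformly bounded derivatives. These operators are therefore bounded on polynomially weighted $L^2$ spaces. Thus $n_Q\lesssim\|\langle x-x_Q\rangle^{-2}f\|_2$, where $x_Q$ is the centre of $Q$. This is square summable. ∎

## 4. The linear equation with a rough potential

Call a real divergence-free field $A$ *admissible* on $I$ if
$$\|A\|_{L^\infty H^1}+\|\dot A\|_{L^\infty L^2}\lesssim1,\qquad\|P_\mu\Box A\|_{L^2L^2}\lesssim\mu^{0+}.$$
Constants below may depend on these bounds. By (2.7), Lemma 4 and Minkowski's inequality,
$$\mu\|A_\mu\|_W+\|\dot A_\mu\|_W\lesssim\mu^{0+}.\tag{4.1}$$
More generally, for a field with the first bound and for $\beta\ge0$, (2.6) and (2.7) give
$$\|P_\mu\Box A\|_{L^2L^2}\lesssim\mu^\beta\quad\Longrightarrow\quad\|A_\mu\|_{L^2L^s}\lesssim\mu^{\beta-2/s}.\tag{4.2}$$
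So admissible fields lie in $L^2L^q$ for all $6\le q<\infty$.

If $(i\partial_t+\Delta)u=F$ on $I$, then
$$\|\delta_hu\|_{L^2L^2}\le\|D_hF\|_{L^2L^2}+2h^{1/2}\|u\|_{L^\infty L^2},\qquad D_hF(t)=\int_0^he^{-is\Delta}F(t+s)\,ds.\tag{4.3}$$
The dual of (2.4), Hölder's inequality on $[t,t+h]$, and integration in $t$ give
$$\|D_hF\|_{L^2L^2}\lesssim h^{1-\frac3{2q}}\|F\|_{L^2L^r},\qquad \tfrac1r=\tfrac12+\tfrac1q,\quad3\le q\le\infty.\tag{4.4}$$
This also holds for the Laplacian on $\mathbb R^{3N}$ and any of the norms $L^2L^r_k$.

**Frames.** Fix $j$. A *frame* is a strongly continuous family $\Theta(t)$ of unitary operators acting only on the other particles. To measure $u$ in that frame means to measure $\Theta(t)^*u(t)$. A frame commutes with operators on particle $j$ and preserves pointwise $\mathcal K$ inner products. The norms $L^pL^q_j$ and $\|\cdot\|_{\rm loc}$ do not depend on it, whereas $Z$ does.

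The *free frame* is $\Theta=\exp(it\sum_{k\ne j}\Delta_k)$. In it, $\|\delta_hu\|$ is computed with the full Laplacian.

**Lemma 5.**

(i) Let $A$ be admissible, and let $\phi$ be an $H^1$ solution with $\|\phi\|_{L^\infty H^1}\le1$. For each $j$, in the free frame,
$$\|\phi\|_{L^2L^q_j}\lesssim_q1\quad(6\le q<\infty),\qquad\|\phi_\lambda\|_Z\lesssim\lambda^{-1+}.\tag{4.5}$$

(ii) The potential of a finite-energy solution is admissible, with bounds depending only on $\|\mathbf u\|_{L^\infty\mathcal X}$. This remains true if $\kappa$ is replaced by $\kappa\zeta(t)$, with $\zeta$ measurable and $0\le\zeta\le1$.

*Proof.* Suppose $A\in L^2L^q$ and $\phi\in L^2L^q_k$ for all $k$. This holds for $q=6$. Then $L_k(A)\phi\in L^2L^r_k$, while $|A(x_k)|^2\phi$ and $V\phi$ lie in $L^\infty L^2$. By (4.3) and (4.4),
$$\|\delta_h\phi_\lambda\|_{L^2L^2}\lesssim h^{1-\frac3{2q}}+h^{1/2}\lambda^{-1}\qquad(h\le1).\tag{4.6}$$
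Lemma 1 gives $\|\phi_\lambda\|_{L^2L^6}\lesssim\lambda^{-1/2+3/(2q)}$. By Bernstein, $\phi\in L^2L^{\tilde q}_j$ for $6\le\tilde q<2q$.

In case (i), iteration reaches every finite $q$. The $Z$ bound follows from (4.6) and the inequality $h^{1-\varepsilon}\le\lambda^{2\varepsilon}(h+h^{1/2}\lambda^{-1})$, valid for $0<\varepsilon<1/2$.

In case (ii), take $\phi=\psi$. Then (2.3) gives $\|P_\mu\Box A\|_{L^2L^2}\lesssim\mu^{3/\tilde q}$. By (4.2), $A\in L^2L^s$ for $6\le s<4q/3$. We may therefore replace $q$ by $5q/4$ and iterate. ∎

**Proposition 6 (the propagator).** For admissible $A$, there is a unitary propagator $U_A(t,s)$, uniformly bounded on $H^1$, which gives the $H^1$ solutions. The covariant energy $e(t)=\langle\phi,H(A)\phi\rangle$ of such a solution satisfies
$$|e(t)-e(s)|\lesssim|t-s|^{1/4}\|\phi(s)\|_{H^1}^2.\tag{4.7}$$

*Proof.* First let $A\in C^1H^1$ and $\phi\in CH^2\cap C^1L^2$, normalized by $\|\phi\|_{L^\infty H^1}=1$. Then
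$$\dot e=\int J(\phi,A)\cdot\dot A=\sum_j\langle\phi,[L_j(\dot A)+2A\cdot\dot A]\phi\rangle.$$
The second term is bounded by $C\|A\|_6\|\dot A\|_2\|\phi\|_6^2$.

Decompose the integral of the first term into pieces $\int_I\langle\phi_\lambda,L_j(\dot A_\mu)\phi_\nu\rangle$. By symmetry we may assume $\lambda\le\nu$, and then $\mu\lesssim\nu$.

- If $\lambda\le2^{-10}\nu$, then (3.8), (4.1) and (4.5) bound the piece by $\nu^{-3/4+}$.
- Otherwise, interpolating between $L^2L^2$ and $L^2L^6$ gives $\|\phi_\nu\|_{L^2L^4}\lesssim\nu^{-5/8+}$. Hölder bounds the piece by $\nu^{-1/4+}$.
- In either case, Bernstein bounds it by $CT\nu^{1/2}$.

Summing, and undoing the normalization, gives
$$|e(T)-e(0)|\lesssim T^{1/4}\|\phi\|^2_{L^\infty H^1}.$$
The same holds on every subinterval. By (2.1) and conservation of the $L^2$ norm, we can absorb the right side on short intervals. Iterating gives the $H^1$ bound and (4.7). Density extends both to $H^1$ data.

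For general $A$, the fields $A^n=P_{\le n}A$ are uniformly admissible and belong to $C^1H^1$. They converge to $A$ in $L^\infty L^3$. By (2.2), the solutions with a fixed datum at time $s$ are Cauchy in $CL^2$. Their limit is an $H^1$ solution for $A$. Lower semicontinuity and (2.2) give the upper bound for $e(t)-e(s)$. Uniqueness lets us exchange $s$ and $t$. ∎

Write $H(A)=-\Delta_j+L_j(A)+|A(x_j)|^2+V_j+H^{\rm o}(A)$. Here $V_j$ contains the Coulomb terms involving $x_j$, and $H^{\rm o}$ is the Hamiltonian of the other particles. The *$A$-frame* is the propagator of $H^{\rm o}(A)$ from time $0$, given by Proposition 6. For $N=1$ it is the identity. The product rule in the $H^1$–$H^{-1}$ duality gives
$$(i\partial_t+\Delta_j)\Theta^*u=\Theta^*(i\partial_t+\Delta_j-H^{\rm o}(A))u.$$

**Lemma 7.** Let $A,A'$ be admissible. Let $\phi$ be an $H^1$ solution for $A'$, and $w$ an $H^1$ solution for $A$. In the $A$-frame,
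$$\|\phi_\lambda\|_Z\lesssim\lambda^{-1+}\|\phi\|_{L^\infty H^1},\qquad\|w_\lambda\|_Z\lesssim\lambda^{0+}\|w(0)\|_2 .$$

*Proof.* Normalize the norms on the right to be $1$. It suffices to consider $h\le1$.

*The bound for $\phi$.* Let $\phi^\sharp$ be obtained by smoothly cutting off every particle's frequency at $1/h$. Then $\|\phi-\phi^\sharp\|_{L^\infty L^2}\lesssim h$. For every finite $q\ge6$, Lemma 5 and Bernstein give
$$\|(i\partial_t+\Delta)\phi^\sharp\|_{L^2L^2}+\|A(x_k)\cdot\nabla_k\phi^\sharp\|_{L^2L^2}+\|(\nabla A)(x_k)\phi^\sharp\|_{L^2L^2}\lesssim h^{-3/q}.$$
In the second term we use $A\in L^2L^q$. In the third we use $\|\phi^\sharp\|_{L^2L^\infty_k}\lesssim h^{-3/q}$. The quadratic and Coulomb terms are bounded in $L^\infty L^2$.

Hence $(i\partial_t+\Delta_j)\Theta^*\phi^\sharp$ is $O(h^{-3/q})$ in $L^2L^2$. It follows that $\|\delta_h\phi_\lambda\|_{L^2L^2}\lesssim h^{1-3/q}+h^{1/2}\lambda^{-1}$. Conclude as in Lemma 5.

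*The bound for $w$.* With $B=\operatorname{curl}A$, the forcing in the $A$-frame is $\Theta^*$ applied to
$$2p_j\cdot(Aw)+V_jw+|A|^2w+g\,\sigma_j\cdot Bw.$$
After applying $P_\lambda$, the first two terms are $O(\lambda^{1+})$ in $L^2L^2$. This uses $A\in L^2L^q$ and the dual Hardy inequality. The third term is bounded in $L^2L^{6/5}$. By (4.4), these three terms satisfy the desired bound.

Since $Bw\in L^\infty L^1$, we have $\|P_\lambda(Bw)\|_{L^2L^{6/5}}\lesssim\lambda^{1/2}$. Thus $\|\delta_hw_\lambda\|_{L^2L^2}\lesssim\lambda^{1+}h+\lambda^{1/2}h^{1/2}$. With Lemma 1, this gives the preliminary estimate
$$\|w_\lambda\|_Z+\|w_\lambda\|_{L^2L^6}\lesssim\lambda^{1/2+}.\tag{4.8}$$

Now decompose $w=\sum w_\nu$ in the spin term. By (4.8) and Bernstein, $\|w_\nu\|_{L^2L^\infty}\lesssim\nu^{1+}$. So the frequencies $\nu<2^{10}\lambda$ contribute $O(\lambda^{1+})$ in $L^2L^2$, which is acceptable.

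For the other frequencies we use duality. Let $\|\eta\|_{L^2L^2}=1$, and put
$$v(t)=P_\lambda D_h^*\eta(t)=P_\lambda\int_{t-h}^te^{i(t-s)\Delta}\eta(s)\,ds.$$
Directly, $\|v\|_{L^\infty L^2}\lesssim h^{1/2}$, $\|v\|_{L^2L^2}\lesssim h$ and $\|\delta_{h'}v\|_{L^2L^2}\lesssim\min(h,h')$. Together with the dual of (4.4), this gives $\|v\|_Z+\|v\|_{L^2L^6}\lesssim h^{1/2}$.

Only frequencies comparable to $\nu$ in $B$ contribute. By (3.7), (4.1) and (4.8),
$$\sum_{\nu\ge2^{10}\lambda}\Big|\iint\langle v,\sigma_j\cdot B\,\Theta^*w_\nu\rangle\Big|\lesssim h^{1/2}\lambda^{1/2}\sum_{\nu\ge2^{10}\lambda}\nu^{-1/2+}\lesssim\lambda^{0+}h^{1/2}.$$
This completes the proof. ∎

## 5. Local smoothing

**Proposition 8.** If $A$ is admissible and $\phi$ is an $H^1$ solution with $\|\phi\|_{L^\infty H^1}\le1$, then for every $j$,
$$\|\phi_\lambda\|_{\rm loc}\lesssim\lambda^{-3/2+}.$$

*Proof.* Work in the free frame. Suppose that, for some $0<\gamma\le1/2$,
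$$\|\phi_\lambda\|_{\rm loc}\lesssim\lambda^{-3/2+\gamma+}\quad\text{for all }\lambda.\tag{5.1}$$
This is trivial for $\gamma=1/2$. We show that it then holds with $\gamma/2$, which proves the proposition by iteration.

Fix $Q$ and $\lambda\ge2$. Put
$$u=\phi_\lambda,\qquad m(x)=\langle x-x_Q\rangle,\qquad\mathcal D=\nabla m\cdot p_j+p_j\cdot\nabla m.$$
The Morawetz identity is $i[-\Delta_j,\mathcal D]=4p_j\cdot(D^2m)p_j-\Delta^2m$, and $D^2m\ge\langle x-x_Q\rangle^{-3}$.

Differentiate $\langle\phi,P_\lambda\mathcal DP_\lambda\phi\rangle$, which is $O(\lambda^{-1})$. This is legitimate because $P_\lambda\mathcal DP_\lambda$ is bounded on $H^1$. It commutes with $H^{\rm o}$. We obtain
$$\|\nabla_ju\|^2_{L^2(I\times Q)}\lesssim\lambda^{-1}+\Big|\operatorname{Im}\int_I\big\langle\mathcal Du,P_\lambda(L_j(A)+|A|^2+V_j)\phi\big\rangle\Big|.\tag{5.2}$$
Since $\|u\|_{\rm loc}\lesssim\lambda^{-1}\|\nabla_ju\|_{\rm loc}$, it suffices to bound the right side by $\lambda^{-1+\gamma+}$, uniformly in $Q$.

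All derivatives of $m$ of positive order are bounded. Therefore $\lambda^{-1}P_\lambda\mathcal Du$ obeys the same Lebesgue, local and $Z$ bounds as $u$. For $Z$, use the commutator argument preceding (3.3).

Call $\lambda'$ *near* if $2^{-10}\lambda<\lambda'<2^{10}\lambda$, and *far* otherwise. Let $\varphi=\sum_{\rm near}\phi_{\lambda'}$, so that $P_\lambda\varphi=u$. For far $\lambda'$, write $\nu=\max(\lambda,\lambda')$ and $\rho=\min(\lambda,\lambda')$.

*The quadratic term.* Both $A$ and $\phi$ lie in $L^2L^q$ for all finite $q\ge6$. Hence $\nabla_j(|A|^2\phi)\in L^1L^s$, where $1/s=1/2+2/q$. Bernstein gives $\|P_\lambda(|A|^2\phi)\|_{L^1L^2}\lesssim\lambda^{-1+}$. Since $\|\mathcal Du\|_{L^\infty L^2}\lesssim1$, this is acceptable.

*The term $L_j(A)$, far frequencies.* Only $A_\mu$ with $\mu\sim\nu$ contributes. By (3.7), (4.1), (4.5) and (5.1), each piece is bounded by
$$\lambda\,\nu^{-1+}\rho^{1/2}\big(\nu^{-1}\rho^{-1/2}+\nu^{-3/2+\gamma}\big)\lesssim\lambda\nu^{-2+\gamma+}.$$
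The sum is $O(\lambda^{-1+\gamma+})$.

*The term $L_j(A)$, near frequencies.* We may replace $A$ by $A^\flat=P_{\le C\lambda}A$. Write
$$P_\lambda L_j(A^\flat)\varphi=2A^\flat\cdot p_ju+2[P_\lambda,A^\flat]\cdot p_j\varphi+gP_\lambda(\sigma_j\cdot\operatorname{curl}A^\flat\,\varphi).$$
The operator $A^\flat\cdot p_j$ is symmetric, so the first term enters (5.2) only through $[A^\flat\cdot p_j,\mathcal D]$. This is a first-order operator with coefficients bounded by $C(|A^\flat|+|\nabla A^\flat|)$. For the second term, let $k_\lambda$ be the kernel of $P_\lambda$ and use
$$|[P_\lambda,f]v(x)|\le\int_0^1\!\!\int|y||k_\lambda(y)||\nabla f(x-sy)||v(x-y)|\,dy\,ds,\qquad\||y|k_\lambda\|_1\lesssim\lambda^{-1}.\tag{5.3}$$

All three contributions are therefore bounded by sums over $\mu\lesssim\lambda$ of averages of
$$C\lambda\iint|n||u_1||u_2|.$$
Here $n$ is a translate of $A_\mu$ or $\nabla A_\mu$, and $u_1,u_2$ are translates of near pieces of $\phi$. By Cauchy–Schwarz and (3.5), the total is
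$$\lesssim\lambda\cdot\lambda^{1/2+}\cdot\lambda^{-3/2+\gamma}\cdot\lambda^{-1}=\lambda^{-1+\gamma+}.$$

*The Coulomb terms.* Consider $G=|y|^{-1}$, with $y=x_j-R_l$ or $y=x_j-x_k$. Let $L^q_y$ denote the $L^q$ norm in $y$ of the $L^2$ norm in $(x_i)_{i\ne j}$.

Estimate (2.4) for the full Laplacian holds in $L^2L^6_y$, by separating the relative and centre-of-mass motions as in [Y]. The operator $P_\lambda$ is a convolution in $y$, so Bernstein's inequality also holds in $y$. The proof of the first estimate in (3.4), with (4.5), now gives
$$\|\phi_\lambda\|_{L^2L^6_y}\lesssim\lambda^{-1/2+},\qquad\|\phi_\lambda\|_{L^2L^\infty_y}\lesssim\lambda^{0+}.$$
By scaling, $\|G_\mu\|_{6/5}\lesssim\mu^{-3/2}$ and $\|\nabla G_\mu\|_{3/2}\lesssim1$ for $\mu\ge2$. Also $\nabla G_1\in L^\infty$.

For far frequencies, only $G_\mu$ with $\mu\sim\nu$ contributes. Put the higher-frequency wave function in $L^2L^6_y$ and the lower one in $L^2L^\infty_y$. Each piece is $O(\lambda\nu^{-2+})$, and the sum is $O(\lambda^{-1+})$.

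For near frequencies, put $G^\flat=P_{\le C\lambda}G$ and write $P_\lambda(G\varphi)=G^\flat u+[P_\lambda,G^\flat]\varphi$. The first term enters through $[G^\flat,\mathcal D]=2i\nabla m\cdot\nabla G^\flat$. For the second, use (5.3). Both are bounded by averages of $C\int_I\int_{\mathbb R^{3N}}|\nabla G^\flat||u_1||u_2|$, with translated factors as above. Hölder with exponents $(3/2,6,6)$, or $(\infty,2,2)$ for $G_1$, bounds this by $\lambda^{-1+}$.

All terms in (5.2) have the required bound. ∎

## 6. Uniqueness

For a right-continuous Hilbert-valued function $G$ on $I$, put
$$\|G\|_{V^2}=\sup_t\|G(t)\|+\sup_{t_0<t_1<\cdots}\Big(\sum_l\|G(t_{l+1})-G(t_l)\|^2\Big)^{1/2}.$$
Define $\|w\|_{\mathcal V_A}=\|U_A(0,t)w\|_{V^2(L^2)}$ and $\|z\|_{\mathcal V}=\|e^{it\omega}z\|_{V^2(H^{1/2})}$.

**Proposition 9.** Let $A,A'$ be admissible, and let $\phi$ be an $H^1$ solution for $A'$ with $\|\phi\|_{L^\infty H^1}\le1$. For $w\in L^\infty H^1$ and divergence-free $z$,
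$$\Big|\int_I\langle w,L_j(\operatorname{Re}z)\phi\rangle\Big|\lesssim T^{1/100}\|w\|_{\mathcal V_A}\|z\|_{\mathcal V}.$$

*Proof.* Extend $L_j$ complex-linearly, and let $b$ be $z$ or $\bar z$. Set
$$\Lambda_\nu=\sum_{\max(\lambda_1,\lambda_2)=\nu}\ \sum_{\mu\lesssim\nu}\int_I\langle w_{\lambda_1},L_j(b_\mu)\phi_{\lambda_2}\rangle.$$
The form $\langle w,L_j(b)\phi\rangle$ is continuous on $H^1\times H^{1/2}\times H^1$. Its integral is therefore $\sum_\nu\Lambda_\nu$.

First take step functions
$$w=\sum_l1_{I_l}U_A(t,0)w^l,\qquad z=\sum_k1_{I'_k}e^{-it\omega}z^k,$$
with coefficient sequences in the unit balls of $\ell^2L^2$ and $\ell^2H^{1/2}$. In the $A$-frame, (3.1), Lemmas 4 and 7, and Proposition 8 give
$$\|w_\lambda\|_Z\lesssim\lambda^{0+},\qquad\|b_\mu\|_W\lesssim\mu^{-1/2},\qquad\|\phi_\lambda\|_Z+\lambda^{1/2}\|\phi_\lambda\|_{\rm loc}\lesssim\lambda^{-1+}.$$
The first bound extends to $w^l\in L^2$ by density.

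If $\lambda_1,\lambda_2$ are separated by a factor of at least $2^{10}$, then $\mu\sim\nu$. By (3.8), the summand is
$$\lesssim\nu^{1/2+}\,\nu^{-3/4}\min(\lambda_1,\lambda_2)\,\lambda_2^{-1}\lesssim\nu^{-1/4+}.$$
Otherwise, (3.6) bounds it by
$$\nu^{0+}\min(\mu^{-1/12},\mu\nu^{-1/2})\lesssim\nu^{-1/26+}.$$
Hence $|\Lambda_\nu|\lesssim\nu^{-1/30}$.

If the coefficient sequences are instead bounded in $\ell^\infty$, Bernstein gives $|\Lambda_\nu|\lesssim T\nu^3$. Fix the two partitions and apply bilinear complex interpolation with parameter $1/100$. For $r=200/99>2$, this gives
$$|\Lambda_\nu|\lesssim T^{1/100}\nu^{-3/1000}\|(w^l)\|_{\ell^rL^2}\|(z^k)\|_{\ell^rH^{1/2}}.\tag{6.1}$$

We finish with the step decomposition of Koch and Tataru (see [HHK]). Let $\|G\|_{V^2}\le1$. Starting a new step whenever $G$ has moved by $2^{-k}$ gives a uniform $2^{-k}$-approximation with at most $1+4^k$ steps. The difference of consecutive approximations has coefficients of $\ell^r$ norm $O(2^{-k}4^{k/r})$. These norms are summable because $r>2$.

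Each $\Lambda_\nu$ is continuous under uniform convergence in $L^2\times H^{1/2}$. Thus (6.1) holds for general $w,z$, with their $V^2$ norms on the right. Sum over $\nu$. ∎

**Proof of Theorem (a).** By subdivision and time translation, it suffices to treat $I=[0,T]$ with $T$ small in terms of $R$. Both potentials are admissible by Lemma 5. Put
$$\theta=\psi-\psi',\quad a=A-A',\quad z=a+i\omega^{-1}\dot a,\quad D=\|\theta\|_{\mathcal V_A}+\|z\|_{\mathcal V}.$$
Let $d=\|\mathbf u(s)-\mathbf u'(s)\|_{\mathcal X_-}$. Since $\Box a+a\in L^\infty H^{-1/2}$, (2.7) shows that $\|z\|_{\mathcal V}<\infty$.

For $\tilde A\in\{A,A'\}$ and $\phi\in\{\psi,\psi'\}$, we have
$$\iint|w||b||\tilde A||\phi|\le\|w\|_{L^\infty L^2}\|b\|_{L^\infty L^3}\|\tilde A\|_{L^2L^{12}}\|\phi\|_{L^2L^{12}}\lesssim T^{1/6}\|w\|_{L^\infty L^2}\|b\|_{L^\infty H^{1/2}}.\tag{6.2}$$
The factor $T^{1/6}$ comes from interpolating between $L^2L^6$ and $L^2L^{24}$.

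The difference satisfies
$$i\dot\theta=H(A)\theta+\sum_j\big[L_j(a)+((A+A')\cdot a)(x_j)\big]\psi'.$$
To estimate the increments of $U_A(0,t)\theta$ over a partition, test this equation with
$$w=\sum_l1_{[t_l,t_{l+1})}U_A(t,0)w^l,\qquad w^l\in H^1,\quad\sum_l\|w^l\|_2^2\le1.$$
Such a function has $\|w\|_{\mathcal V_A}\le3$. Proposition 9 and (6.2) give
$$\|\theta\|_{\mathcal V_A}\lesssim d+T^{1/100}\|z\|_{\mathcal V}.$$
In particular, $D<\infty$.

Likewise, by (2.7) and duality, the variation of $e^{it\omega}z$ is bounded by the supremum of $|\iint b\cdot(\Box a+a)|$. Here $b$ ranges over real parts of divergence-free piecewise free waves with $\mathcal V$ norm at most $3$. We have
$$\int b\cdot(J-J')=\sum_j\operatorname{Re}\big\langle\theta,[L_j(b)+2A\cdot b](\psi+\psi')\big\rangle+2\sum_j\langle\psi',(a\cdot b)\psi'\rangle,$$
with the fields evaluated at $x_j$. Proposition 9 and (6.2) control the time integral of the first sum. The second sum is $O(\|a\|_3\|b\|_3)$, and $|\int b\cdot a|\le\|a\|_2\|b\|_2$.

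Altogether, $D\le Cd+CT^{1/100}D$. For small $T$ this gives $D\le2Cd$, which proves (a). ∎

## 7. Existence and conservation

We use a conservative Galerkin scheme, as in [MCHL]. The energy need not be bounded below, so we modify the coupling in a way that preserves the cancellation of $\int J\cdot\dot A$.

Let the datum have norm at most $R$, energy $\mathcal E_0$ and field energy $\mathcal F_0$. Put
$$\Phi(s)=s+(s-\mathcal F_0-1)_+^3.$$
Let $\Pi_n$ be the sharp Fourier projection onto $|\xi|\le n$, in either $\mathbb R^{3N}$ or $\mathbb R^3$. With projected data, solve
$$i\dot\psi_n=\Pi_nH(A_n)\psi_n,\qquad\Box A_n=-\kappa\zeta_n\Pi_n\mathbb PJ(\psi_n,A_n),\qquad\zeta_n=\frac1{\Phi'(\mathcal F(A_n))}\in(0,1].$$
This is a locally Lipschitz ODE on the range of the projections. It conserves $\|\psi_n\|_2$. With $e_n=\langle\psi_n,H(A_n)\psi_n\rangle$, it also satisfies
$$\dot e_n=\int J(\psi_n,A_n)\cdot\dot A_n=-\frac d{dt}\Phi(\mathcal F(A_n)).\tag{7.1}$$
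The function $\Phi$ grows cubically, while the negative term in (2.1) is at most quadratic in $\mathcal F$. The solutions therefore exist on $[-1,1]$ and are bounded there in $\mathcal X$ by $C(R)$.

Their time derivatives are bounded in $H^{-1}\times L^2\times H^{-1}$. Along a subsequence, $\mathbf u_n(t)\rightharpoonup\mathbf u(t)$ in $\mathcal X$ for every $t$, and $\zeta_n\rightharpoonup\zeta$ weak-$*$ in $L^\infty$.

By Rellich's theorem, $A_n(t)\to A(t)$ in $L^3_{\rm loc}$. Since these fields are bounded in $L^3$, we get $(A_n-A)(x_j)f\to0$ in $L^2$ for each fixed $f\in H^1$. Testing against smooth functions gives $i\dot\psi=H(A)\psi$.

Consequently $\|\psi(t)\|_2=\|\psi_0\|_2$. So $\psi_n(t)\to\psi(t)$ strongly in $L^2$, and by interpolation in every $L^3_j$. It follows that $(A_n-A)(x_j)\psi_n\to0$ in $L^2$. For every $t$, we obtain
$$J(\psi_n,A_n)\rightharpoonup J(\psi,A)\ \text{ in }L^{3/2},\qquad e(t):=\langle\psi,H(A)\psi\rangle\le\liminf e_n(t).$$
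The tested currents converge boundedly and pointwise in time, so they may be multiplied by $\zeta_n$. Thus $\Box A=-\kappa\zeta\mathbb PJ$.

By Lemma 5(ii), $A$ is admissible. By (4.7), there is $T_0(R)>0$ such that $|e(t)-e(0)|\le1/2$ for $|t|\le T_0$. For these times, (7.1) gives
$$\limsup_n\Phi(\mathcal F(A_n(t)))\le\mathcal E_0-e(t)\le\mathcal F_0+\tfrac12.$$
Hence $\zeta_n(t)=1$ for all sufficiently large $n$, and $\zeta=1$ on $[-T_0,T_0]$. We have constructed a solution of (MP). The same inequality and lower semicontinuity give $\mathcal E(t)\le\mathcal E_0$.

Now take any finite-energy solution bounded by $R$. By (a), it agrees near each time $s$ with the solution just constructed from $\mathbf u(s)$. Thus $\mathcal E(t)\le\mathcal E(s)$ whenever $|t-s|\le T_0(R)$. Exchanging $s$ and $t$ proves energy conservation.

If $\|\nabla A\|_2$ remains bounded on a bounded interval, conservation and (2.1) bound $\|\psi\|_{H^1}$ and $\|\dot A\|_2$. Integration then bounds $\|A\|_2$. The solution extends by the uniform local existence time. This proves (c).

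## 8. Continuity and regularity

**End of the proof of (b).** For two states, write again $\theta=\psi-\psi'$ and $a=A-A'$. Direct expansion gives
$$\begin{aligned}\mathcal E(\mathbf u)-\mathcal E(\mathbf u')-d\mathcal E(\mathbf u')(\mathbf u-\mathbf u')={}&\langle\theta,H(A)\theta\rangle+\mathcal F(a)\\&+2\operatorname{Re}\langle\theta,(H(A)-H(A'))\psi'\rangle+\sum_j\|a(x_j)\psi'\|_2^2.\end{aligned}$$
The first two terms on the right are the analogue of the error functional of [MCHL]. Their formal time derivatives contain $\int J(\theta,A)\cdot\dot a$ with opposite signs. The identity lets us work with the conserved energies, without differentiating a rough solution.

By (2.1), (2.2) and Young's inequality, on bounded subsets of $\mathcal X$,
$$\|\mathbf u-\mathbf u'\|_{\mathcal X}^2\lesssim|\mathcal E(\mathbf u)-\mathcal E(\mathbf u')|+|d\mathcal E(\mathbf u')(\mathbf u-\mathbf u')|+\|\mathbf u-\mathbf u'\|^2_{\mathcal X_-}.\tag{8.1}$$

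Let $\mathbf u_n$ be solutions with $\mathbf u_n(0)\to\mathbf u(0)$ in $\mathcal X$, and let $t_n\to t$ in their common local interval of existence. The solution $\mathbf u$ is continuous in $\mathcal X_-$ by interpolation. So (a) gives $\mathbf u_n(t_n)\to\mathbf u(t)$ in $\mathcal X_-$, and hence weakly in $\mathcal X$. The energies converge by conservation.

By (8.1), the convergence is strong in $\mathcal X$. This proves both continuity in time and locally uniform continuous dependence. Finitely many repetitions cover any compact subinterval of the lifespan. ∎

**Proof of (d).** Let the datum lie in $\mathcal X_+$, and work on a compact subinterval of the lifespan. The function $H(A(t))\psi_0$ is bounded in $L^2$, and
$$\frac d{dt}\|\psi-\psi_0\|_2^2=2\operatorname{Im}\langle\psi-\psi_0,H(A)\psi_0\rangle.$$
Together with (2.7), this gives $\|\mathbf u(h)-\mathbf u(0)\|_{\mathcal X_-}\lesssim|h|$. Apply (a) to $\mathbf u(\cdot+h)$ and $\mathbf u$. We obtain $H(A)\psi=i\dot\psi\in L^\infty L^2$, and therefore $\psi\in L^\infty H^2$.

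The map $J:H^2\times H^1\to H^1$ is locally Lipschitz, by the embeddings $H^2\subset L^\infty_j$ and $H^1\subset L^4_j\cap L^6_j$. The wave energy estimate gives $(A,\dot A)\in C(H^2\times H^1)$. Kato's theorem then gives $\psi\in CH^2\cap C^1L^2$.

Suppose now that data converge in $\mathcal X_+$. The preceding bounds are uniform, and the solutions converge in $C\mathcal X$ by (b). By (2.2) and Proposition 6, $U_{A_n}(t,s)\to U_A(t,s)$ strongly on $L^2$, uniformly in $t,s$. Difference quotients give
$$\dot\psi(t)=U_A(t,0)\dot\psi(0)-i\int_0^tU_A(t,s)\dot H(s)\psi(s)\,ds,$$
where $\dot H=\sum_j[L_j(\dot A)+2(A\cdot\dot A)(x_j)]$. As an operator from $H^2$ to $L^2$, $\dot H$ is locally Lipschitz in $(A,\dot A)\in H^1\times H^1$.

Put
$$d_n=\|\dot\psi_n-\dot\psi\|_2+\|A_n-A\|_{H^2}+\|\dot A_n-\dot A\|_{H^1}.$$
Equivalence of graph norms gives $\|\psi_n-\psi\|_{H^2}\lesssim d_n+o(1)$. The last Duhamel formula and the wave energy estimate then give $d_n(t)\le o(1)+C|\int_0^td_n|$. Gronwall's inequality completes the proof. ∎

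## References

- [BT] I. Bejenaru, D. Tataru, *Global wellposedness in the energy space for the Maxwell–Schrödinger system*, Comm. Math. Phys. 288 (2009); arXiv:0712.0098.
- [FLL] J. Fröhlich, E. H. Lieb, M. Loss, *Stability of Coulomb systems with magnetic fields I*, Comm. Math. Phys. 104 (1986).
- [GMM] P. Germain, N. J. Mauser, J. Möller, *Local wellposedness and global weak solutions of the Pauli–Darwin/Poisswell equations*, arXiv:2506.22333.
- [GNS] Y. Guo, K. Nakamitsu, W. Strauss, *Global finite-energy solutions of the Maxwell–Schrödinger system*, Comm. Math. Phys. 170 (1995).
- [HHK] M. Hadac, S. Herr, H. Koch, *Well-posedness and scattering for the KP-II equation in a critical space*, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009).
- [Ka] T. Kato, *Integration of the equation of evolution in a Banach space*, J. Math. Soc. Japan 5 (1953).
- [KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).
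- [K1] T. F. Kieffer, *Time global finite-energy weak solutions to the many-body Maxwell–Pauli equations*, arXiv:1904.06748.
- [K2] T. F. Kieffer, *The Maxwell–Pauli equations*, thesis, arXiv:2005.06556.
- [LLS] E. H. Lieb, M. Loss, J. P. Solovej, *Stability of matter in magnetic fields*, Phys. Rev. Lett. 75 (1995).
- [MCHL] C. Ma, L. Cao, J. Huang, Y. Lin, *Mathematical and numerical analysis of the time-dependent Maxwell–Schrödinger equations in the Coulomb gauge*, arXiv:1703.02265.
- [NW] M. Nakamura, T. Wada, *Global existence and uniqueness of solutions to the Maxwell–Schrödinger equations*, Comm. Math. Phys. 276 (2007); arXiv:math/0607039.
- [P] K. Petersen, *Existence of a unique local solution to the many-body Maxwell–Schrödinger initial value problem*, arXiv:1402.3680.
- [Y] K. Yajima, *Existence of solutions for Schrödinger evolution equations*, Comm. Math. Phys. 110 (1987).
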